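\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}

\title{Independent subsets and unit distances in $\ell_p$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from the expansions by an independent subset studied in \cite{BCV}, we treat the unit distance and distinct distance problems of Erd\H{o}s for the $\ell_p$ norms. For all but countably many $p$ we find an algebraically independent set $H$ in which every positive real has a canonical finite support. From it we obtain two non-archimedean absolute values on $\R$ with $|x|_1|x^p|_2=x$ for all $x>0$. We deduce that, for these $p$, any $n$ points of the $\ell_p$ plane span $O(n\log^2n)$ unit distances and $\Omega(n)$ distinct distances. The first bound is sharp up to a factor $\log n$, and the second up to a constant. We also show that in dimension three the number of unit distances is at most $n^{1+o(1)}$.
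\end{abstract}

\maketitle

\section{Introduction}

Erd\H{o}s \cite{Er1} asked how often the distance $1$ can occur among $n$ points of the plane, and how few distinct distances these points can determine. He conjectured that the answer to the first question is $n^{1+o(1)}$. For the Euclidean norm this was disproved in 2026, see \cite{A+}. Both questions have long been studied for other norms \cite[Chapter 5]{BMP}, among which the $\ell_p$ norms, $1<p<\infty$, are the basic examples.

In every strictly convex normed plane there are $O(n^{4/3})$ unit distances, by the methods of \cite{SST,Sz}. Matou\v{s}ek \cite{Ma} proved an almost linear bound for a comeagre set of norms. Alon, Buci\'c and Sauermann \cite{ABS} improved it to $O(n\log n)$, in all dimensions, and showed that typical norms have $(1-o(1))n$ distinct distances. These results rest on Baire category in the space of all norms and say nothing about a prescribed family. For the $\ell_p$ planes with $p\neq2$, the best bounds known to us are $O(n^{4/3})$ unit distances and $\Omega(n^{4/5})$ distinct distances \cite{Ga}. The latter has been raised to $\Omega(n^{6/7-\varepsilon})$ for integer $p$ \cite{AQ}.

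In this paper we determine both exponents for all but countably many $p$. Write $u_{p,d}(n)$ for the largest number of pairs at $\ell_p$-distance $1$ among $n$ points of $\R^d$. For $p$ outside a countable set we prove
\[
\frac{n\log n\,\log\log n}{\log\log\log n}\ \ll\ u_{p,2}(n)\ \ll\ n\log^2n,
\qquad u_{p,3}(n)=n^{1+o(1)}.
\]
Thus the bound conjectured by Erd\H{o}s holds in almost every $\ell_p$ plane. It even holds in dimension three, where the Euclidean norm allows more than $n^{4/3}$ unit distances \cite{Er2}. From dimension four on, the count is quadratic for every $p$. We also prove that among $n$ points of the plane, one has $\Omega(n)$ distinct distances to the others. The exponents that we do not cover include the rational ones. Under Schanuel's conjecture all the results extend to irrational algebraic $p$.

The approach comes from the $H$-structures of Berenstein, Carmona and Vassiliev \cite{BCV}, which build on \cite{DMS,BV}. They name a dense independent set $H$ and show that each tuple depends on a unique smallest finite subset of $H$, its $H$-basis. Dependence in the expansion is then read off from these supports. It is this device that we use, rather than their theorems on forking.

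The coordinate differences $x$ of a configuration satisfy many algebraic relations, and so do their powers $x^p$, so at first there is no suitable independent set. One appears when $x$ and $x^p$ are placed in two independent copies of $\R$ and multiplied. Every positive real then has an $H$-basis, and by weighting the elements of $H$ we get the product formula of the abstract. The counting uses only this formula.

The transcendence input is a theorem of Bays, Kirby and Wilkie \cite{BKW}, related to Zilber's work on raising to powers \cite{Zi}. Our independence statement is a version for tori of Debarre's criterion for subvarieties to fill up an abelian variety \cite{De}. The halving argument in Lemma \ref{lists} is the one behind heavy path decompositions \cite{ST}, and the use of valuations on $\R$ in plane geometry goes back to Monsky \cite{Mo}. The closest earlier work is \cite{ABS}, where the unit vectors of a typical norm are split into boundedly many $\Q$-linearly independent sets. Our lower bound shows that no such splitting exists for the norms treated here.

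The sections are arranged in the following way. In section \ref{sec:free} we define free exponents, construct $H$ and prove the product formula. In section \ref{sec:examples} we see that all but countably many exponents are free. Section \ref{sec:plane} deals with the plane and section \ref{sec:space} with dimension three. Section \ref{sec:lower} contains the lower bounds.

\section{Free exponents: definition and first properties}\label{sec:free}

Let $p>1$ be a real number. We regard the multiplicative group $\R_{>0}$ as a vector space over $\Q$.

\begin{notation}
For a subset $X$ of a field of characteristic zero, $\td(X)$ is the transcendence degree of $\Q(X)$ over $\Q$. Bars without a subscript denote the usual absolute value or the cardinality of a set.
\end{notation}

\begin{defn}\label{free}
We call $p$ \emph{free} if for all multiplicatively independent $\gamma_1,\dots,\gamma_n\in\R_{>0}$,
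\[
\td(\gamma_1,\dots,\gamma_n)+\td(\gamma_1^p,\dots,\gamma_n^p)\geq n .
\]
\end{defn}

Fix an algebraically closed field $\Omega$ and two field embeddings $\iota_1,\iota_2:\R\to\Omega$ whose images are algebraically independent from each other over $\Q$. We take $\Omega$ of infinite transcendence degree over the two images. Define a group homomorphism
\[
\theta:\R_{>0}\to\Omega^\times,\qquad \theta(\gamma)=\iota_1(\gamma)\,\iota_2(\gamma^p).
\]
We need the following consequence of \cite[Lemma 4]{Ax}.

\begin{fact}\label{ax}
Let $E\subset\Omega$ be an algebraically closed subfield. Let $t_1,\dots,t_r\in\Omega^\times$ be multiplicatively independent modulo $E^\times$, and let $c_1,\dots,c_r\in E$. If $\sum_i c_i\,Dt_i/t_i=0$ for every derivation $D$ of $\Omega$ that vanishes on $E$, then all $c_i$ are zero.
\end{fact}

\begin{prop}\label{indep}
Assume $p$ is free.If $\gamma_1,\dots,\gamma_n\in\R_{>0}$ are multiplicatively independent, then $\theta(\gamma_1),\dots,\theta(\gamma_n)$ are algebraically independent over $\Q$.
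\end{prop}

\begin{proof}
We argue by induction on $n$, the case $n=0$ being trivial. Let $\Gamma$ be the group generated by the $\gamma_i$, and let $E$ be the algebraic closure of $\Q(\theta(\Gamma))$ in $\Omega$. We have to show that $\td(E)\geq n$. Put
\[
\Gamma_0=\{\gamma\in\Gamma:\iota_1(\gamma)\in E\}.
\]
The group $\Gamma/\Gamma_0$ is torsion-free. After changing the basis of $\Gamma$ we may therefore assume that $\gamma_1,\dots,\gamma_m$ is a basis of $\Gamma_0$.

\textbf{Case 1:} $m=n$. Then $E$ contains all $\iota_1(\gamma_i)$, hence all $\iota_2(\gamma_i^p)$. The two copies of $\R$ are independent and $p$ is free, so $\td(E)\geq n$.

\textbf{Case 2:} $m<n$. Write $h_i=\theta(\gamma_i)$ and $t_i=\iota_1(\gamma_i)$, and suppose that the $h_i$ are dependent. Differentiating a polynomial relation of least degree, we get $c_1,\dots,c_n\in E$, not all zero, such that
\begin{equation}\label{rel}
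\sum_{i\leq n}c_i\,Dh_i/h_i=0\quad\text{for every derivation $D$ of $\Omega$.}
\end{equation}
By induction $h_1,\dots,h_m$ are independent, so a derivation can take arbitrary values on them. Hence $c_i\neq0$ for some $i>m$.

Let $D$ be a derivation that vanishes on $E$. There is a derivation $D'$ of $\Omega$ that agrees with $D$ on $\iota_1(\R)$ and vanishes on $\iota_2(\R)$. Indeed, it is enough to prescribe $D'$ on transcendence bases of these two fields, and the union of the bases is independent. We have $D'h_i/h_i=Dt_i/t_i$, and $Dt_i=0$ for $i\leq m$. So \eqref{rel}, applied to $D'$, gives
\[
\sum_{i>m}c_i\,Dt_i/t_i=0 .
\]
By the definition of $\Gamma_0$, the elements $t_{m+1},\dots,t_n$ are multiplicatively independent modulo $E^\times$. This contradicts Fact \ref{ax}.
\end{proof}

Assume that $p$ is free, fix a basis $\mathcal B$ of $\R_{>0}$ over $\Q$, and put $H=\theta(\mathcal B)$. By the proposition, $H$ is an infinite algebraically independent set, and $\Omega$ has infinite transcendence degree over it. So $(\Omega,H)$ is an $H$-structure in the sense of \cite[Definition 2.3]{BCV}, associated to the type of a transcendental element. If $\gamma=b_1^{q_1}\cdots b_r^{q_r}$ with distinct $b_i\in\mathcal B$ and non-zero $q_i\in\Q$, then the $H$-basis of $\theta(\gamma)$ is $\{\theta(b_1),\dots,\theta(b_r)\}$. Since $H$ is independent, we may give its elements any absolute values we like. We choose them so that $\gamma$ is recovered from this support.

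\begin{prop}\label{product}
Assume $p$ is free. There are non-archimedean absolute values $|\cdot|_1,|\cdot|_2:\R\to\R_{\geq0}$, trivial on $\Q$, such that
\begin{equation}\label{pf}
|x|_1\,|x^p|_2=x\qquad\text{for all }x>0 .
\end{equation}
\end{prop}

\begin{proof}
Give the monomial $\theta(b_1)^{k_1}\cdots\theta(b_r)^{k_r}$ the weight $b_1^{k_1}\cdots b_r^{k_r}$. Distinct monomials have distinct weights. For a non-zero element $F$ of the polynomial ring $\Q[H]$, let $|F|_H$ be the largest weight of a monomial occurring in $F$. This is multiplicative and ultrametric, so it defines a non-archimedean absolute value on $\Q(H)$, trivial on $\Q$.

A non-archimedean absolute value extends to any larger field, so we extend $|\cdot|_H$ to $\Omega$. We have $|\theta(x)|_H=x$ for $x$ in the group generated by $\mathcal B$. Every $x>0$ has a positive integer power in this group, so the same holds for all $x>0$. Now put $|x|_j=|\iota_j(x)|_H$ for $j=1,2$.
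\end{proof}

\section{Examples}\label{sec:examples}

We now exhibit free exponents. Only the first example is needed for the unconditional results.

\subsection{Exponentially transcendental exponents}
A real number is \emph{exponentially algebraic} if it is a coordinate of a non-singular real solution of a system $f_1=\dots=f_n=0$ with $f_i\in\mathbb Z[x_1,\dots,x_n,e^{x_1},\dots,e^{x_n}]$. Otherwise it is \emph{exponentially transcendental}. Non-singular solutions are isolated, so only countably many reals are exponentially algebraic.

\begin{fact}[{\cite[Theorem 1.1]{BKW}}]
Let $p\in\R$ be exponentially transcendental and let $\gamma_1,\dots,\gamma_n\in\R_{>0}$ be multiplicatively independent. Then the field $\Q(p,\gamma_1,\dots,\gamma_n,\gamma_1^p,\dots,\gamma_n^p)$ has transcendence degree at least $n$ over $\Q(p)$.
\end{fact}

This degree is at most the sum in Definition \ref{free}, so we obtain:

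\begin{cor}\label{most}
Every exponentially transcendental $p>1$ is free. In particular, all but countably many $p>1$ are free.
\end{cor}

\subsection{Irrational algebraic exponents}
Assume Schanuel's conjecture, and let $p>1$ be algebraic and irrational. We check that $p$ is free. Put $F=\Q(p)$. For a finite-dimensional $\Q$-subspace $L\subset\R$ we have $\td(L)\leq\dim_FFL$, so the conjecture gives
\[
\td(e^L)\geq\dim_\Q L-\dim_FFL .
\]
Let $s=\dim_FF(L\cap pL)$. By submodularity of the transcendence degree,
\[
\td(e^L)+\td(e^{pL})\geq\td(e^{L+pL})+\td(e^{L\cap pL})\geq 2\dim_\Q L-\dim_FFL-s .
\]
Choose $F$-independent $l_1,\dots,l_s\in L$ with $pl_i\in L$. The $2s$ elements $l_i,pl_i$ of $L$ are $\Q$-independent and span an $F$-space of dimension $s$. Hence $\dim_FFL\leq\dim_\Q L-s$, and the right-hand side above is at least $\dim_\Q L$.

\subsection{Exponents that are not free}
If $p$ is free then $2^p$ is transcendental. So no rational number is free, and neither is $\log3/\log2$.

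\textbf{Question} Is $u_{p,2}(n)=n^{1+o(1)}$ for every irrational $p>1$?

\section{Distances in the plane}\label{sec:plane}

Fix a free exponent $p$ and absolute values as in Proposition \ref{product}. We attach to each point of a configuration a short list of numbers. The aim is to recover the difference of two points, up to signs, from its length and the lists of just one of them.

\begin{defn}
Let $|\cdot|_*$ be a non-archimedean absolute value on $\R$, and let $(z_v)_{v\in V}$ be a finite family of reals, possibly with repetitions. For $v\in V$ and $\rho>0$ put
\[
N(v,\rho)=|\{w:|z_v-z_w|_*\leq\rho\}|,\qquad N^-(v,\rho)=|\{w:|z_v-z_w|_*<\rho\}| .
\]
The \emph{list} of $v$ is $\Lambda(v)=\{\rho>0:N(v,\rho)\geq2N^-(v,\rho)\}$. For an integer $t\geq1$, let $\Lambda^t(v)$ consist of its $t$ largest elements, or of all of them if there are fewer.
\end{defn}

\begin{lem}\label{lists}
With this notation:
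\begin{enumerate}
\item $|\Lambda(v)|\leq\log_2|V|$.
\item If $z_v\neq z_w$, then $|z_v-z_w|_*\in\Lambda(v)\cup\Lambda(w)$.
\item For all but at most $|V|^2/2^t$ of the pairs $\{v,w\}$ with $z_v\neq z_w$, we have $|z_v-z_w|_*\in\Lambda^t(v)\cup\Lambda^t(w)$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $N(v,\cdot)$ is non-decreasing, takes values between $1$ and $|V|$, and at least doubles at each element of $\Lambda(v)$. This gives (1).

For (2), let $\rho=|z_v-z_w|_*$. The closed balls of radius $\rho$ around $z_v$ and $z_w$ coincide, while the open ones are disjoint. So one of the open balls contains at most half of the members of the family that lie in the closed ball.

For (3), suppose that $\Lambda(v)\setminus\Lambda^t(v)$ is non-empty and let $\rho$ be its largest element. There are $t$ doublings after $\rho$, so $N(v,\rho)\leq|V|/2^t$. Thus for each $v$, at most $|V|/2^t$ indices $w$ satisfy $|z_v-z_w|_*\in\Lambda(v)\setminus\Lambda^t(v)$. Now apply (2).
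\end{proof}

The pairs left out in (3) will be called \emph{exceptional}.

\begin{prop}\label{assign}
Let $P\subset\R^2$ have $n$ points and let $t\geq1$ be an integer. After discarding at most $3n^2/2^t$ pairs of points of $P$, we can assign each remaining pair to one of its two points in such a way that, for all $a\in P$ and $r>0$, at most $44t^2$ pairs at distance $r$ are assigned to $a$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lists} to $|\cdot|_1$ and the family of first coordinates of the points of $P$, and write $F(a)$ for the set $\Lambda^t(a)$. Define $G(a)$ in the same way from the second coordinates. Next let
\[
V=\{(a,1,f):a\in P,\ f\in F(a)\}\cup\{(a,2,g):a\in P,\ g\in G(a)\},
\]
and put $z_{(a,1,f)}=f^p$ and $z_{(a,2,g)}=-g^p$. Apply the lemma to $|\cdot|_2$ and this family, and write $L(v)$ for $\Lambda^{3t}(v)$.

We discard $\{a,b\}$ if it is exceptional for one of the two coordinates, or if some exceptional pair in $V$ has first entries $a$ and $b$. Since $|V|\leq2tn$ and $4t^2\leq4^t$, we discard at most
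\[
2n^2/2^t+4t^2n^2/2^{3t}\leq3n^2/2^t
\]
pairs.

Let $\{a,b\}$ be a remaining pair, at distance $r$. Put $x=|a_1-b_1|$ and $y=|a_2-b_2|$, so that $x^p+y^p=r^p$. If $xy=0$ we assign the pair to either point. Otherwise put $f=|x|_1$ and $g=|y|_1$. Then $f\in F(a)\cup F(b)$ and $g\in G(a)\cup G(b)$, and by \eqref{pf}
\begin{equation}\label{xy}
x=f\,|x^p|_2,\qquad y=g\,|y^p|_2 .
\end{equation}
By the ultrametric inequality, two of $|x^p|_2$, $|y^p|_2$, $|r^p|_2$ are equal.

\textbf{Case 1:} $|x^p|_2=|r^p|_2$. Then $x=f|r^p|_2$. We assign the pair to a point $c\in\{a,b\}$ with $f\in F(c)$.

\textbf{Case 2:} $|y^p|_2=|r^p|_2$. Then $y=g|r^p|_2$. We assign the pair to a point $c\in\{a,b\}$ with $g\in G(c)$.

\textbf{Case 3:} $|x^p|_2=|y^p|_2$, and some $c\in\{a,b\}$ has both $f\in F(c)$ and $g\in G(c)$. Then $x/y=f/g$. We assign the pair to $c$.

\textbf{Case 4:} $|x^p|_2=|y^p|_2$ and, after renaming the two points, $f\in F(a)$ and $g\in G(b)$. Again $x/y=f/g$, so
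\[
x^p=\frac{r^pf^p}{f^p+g^p},\qquad y^p=\frac{r^pg^p}{f^p+g^p}.
\]
Put $h=|f^p+g^p|_2$. Then \eqref{xy} becomes
\[
x=f\,|r^pf^p|_2/h,\qquad y=g\,|r^pg^p|_2/h .
\]
Now $h=|z_{(a,1,f)}-z_{(b,2,g)}|_2$, so $h\in L(a,1,f)\cup L(b,2,g)$. If $h\in L(a,1,f)$ we assign the pair to $a$, and note that $x$ is determined by $r,f,h$. Otherwise we assign it to $b$, and note that $y$ is determined by $r,g,h$.

Finally fix a point $c$ and a distance $r$. Given $r$, each of $x$, $y$ and $x/y$ determines $(x,y)$. Among the pairs assigned to $c$, the number of possible values of $(x,y)$ is therefore at most $2$ when $xy=0$, at most $t$ in each of Cases 1 and 2, at most $t^2$ in Case 3, and at most $2\cdot t\cdot3t$ in Case 4. The total is at most $11t^2$. Each value leaves at most four positions for the other point.
\end{proof}

\begin{thm}\label{plane}
There are absolute constants $C,c>0$ with the following property. Let $p$ be free and let $P$ be a set of $n\geq2$ points of the $\ell_p$ plane. Then:
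\begin{enumerate}
\item at most $Cn\log^2n$ pairs of points of $P$ are at distance $1$;
\item some point of $P$ has at least $cn$ distinct distances to the other points.
\end{enumerate}
In particular, this holds for all but countably many $p>1$.
\end{thm}

\begin{proof}
For (1), take $t=\lceil2\log_2n\rceil+2$ in Proposition \ref{assign}. No pair is discarded, so there are at most $44t^2n$ unit distances.

For (2), take $t=4$. There are at least $n^2/4$ pairs, and at least $n^2/16$ of them remain. Some point is assigned at least $n/16$ pairs, and at most $704$ of these have the same length.

The last sentence follows from Corollary \ref{most}.
\end{proof}

\section{Dimension three}\label{sec:space}

Fix again a free exponent $p$. Here we have to iterate the construction of lists, and it is convenient to do so inside an ultraproduct. We use Hrushovski's coarse dimension \cite{Hr}, in the way Bays and Breuillard do in \cite{BB}.

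The map $\gamma\mapsto|\gamma|_1$ is a linear endomorphism of $\R_{>0}$. So there is an endomorphism $\sigma$ of $\R_{>0}$ with $|\sigma(|\gamma|_1)|_1=|\gamma|_1$ for all $\gamma$. Then
\[
\pi(\gamma)=\gamma/\sigma(|\gamma|_1)
\]
is a projection onto the subgroup $U=\{m>0:|m|_1=1\}$. By \eqref{pf},
\begin{equation}\label{U}
|m^p|_2=m\qquad\text{for }m\in U .
\end{equation}

Throughout this section we assume, aiming at a contradiction, that there are $\varepsilon>0$ and sets $P_k\subset\R^3$ of sizes $n_k\to\infty$ with at least $n_k^{1+\varepsilon}$ unit distances.

Expand the ordered field $\R$ by a predicate for $P_k$, a constant for $n_k$, and the functions $|x|^p$, $|x|^{1/p}$, $|x|_1$, $|x|_2$ and $\sigma$. For each formula $\varphi(\vec x,\vec y)$ add a function of $\vec y$ that gives the number of solutions in $\vec x$, or $-1$ if there are infinitely many, and repeat this step $\omega$ times. The language is countable. Let $\mathcal R$ be a non-principal ultraproduct of these structures. It is $\aleph_1$-saturated, and \eqref{pf} and \eqref{U} hold in it.

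For a non-empty definable set $X$, the ultraproduct of sets $X_k$, let $\delta(X)\in[0,\infty]$ be the ultralimit of $\log|X_k|/\log n_k$. For a finite tuple $a$ and a countable set $C$, let $\delta(a/C)$ be the infimum of $\delta(X)$ over the $C$-definable sets $X$ containing $a$. The counting functions make $\delta$ continuous in the sense of \cite{Hr}, so the following applies.

\begin{fact}[{\cite[Section 2]{Hr}, \cite[Section 2.1]{BB}}]\label{delta}
Let $C\subset D$ be countable sets and let $a,b$ be finite tuples.
\begin{enumerate}
\item $\delta(a/C)$ depends only on the type of $aC$.
\item $\delta(ab/C)=\delta(a/Cb)+\delta(b/C)$.
\item Every non-empty $C$-definable set $X$ contains a tuple $e$ with $\delta(e/C)=\delta(X)$.
\item There is $a'$ with the same type as $a$ over $C$ and with $\delta(a'/D)=\delta(a/C)$.
\end{enumerate}
\end{fact}

By (3) there are points $a,b$ of the ultraproduct of the $P_k$, at distance $1$, with $\delta(ab)\geq1+\varepsilon$. Since $\delta(a),\delta(b)\leq1$, we have
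\begin{equation}\label{large}
\delta(a/b)\geq\varepsilon,\qquad\delta(b/a)\geq\varepsilon .
\end{equation}
Consider the countable sets $C$ of elements $e$ with $\delta(e/a)=\delta(e/b)=0$. They are closed under countable unions, so one of them minimizes $\delta(a/C)$. We name its elements by constants. By additivity this changes neither $\delta(\cdot/a)$ nor $\delta(\cdot/b)$.

\begin{notation}
For a finite tuple $c$, let $\cl(c)=\{e\in\mathcal R:\delta(e/c)=0\}$. By additivity, $\cl(c)$ contains $\cl(e)$ for every finite tuple $e$ from it. In particular it is a subfield, closed under the functions of the language. Put
\[
A=\cl(a),\qquad B=\cl(b),\qquad K=\cl(\emptyset),
\]
and let $\Pi$ be the group of products $st$ with $s\in A$ and $t\in B$ positive.
\end{notation}

If $e\in A\cap B$, then $\delta(e)=\delta(a)-\delta(a/e)=0$ by the choice of the constants. Therefore
\[
A\cap B=K .
\]

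\begin{lem}\label{oneside}
Let $j\in\{1,2\}$ and let $s,t\in\mathcal R$ with $\delta(s),\delta(t)<\infty$. Then $|s-t|_j\in\cl(s)\cup\cl(t)$.
\end{lem}

\begin{proof}
We may assume $s\neq t$. Take a $\emptyset$-definable set $V$ containing $s,t$ with $\delta(V)<\infty$, and form the lists of its elements with respect to $|\cdot|_j$. The set $\Lambda(s)$ is definable over $s$ by means of the counting functions. By Lemma \ref{lists}(1) it has $O(\log n_k)$ elements in the $k$-th factor. So $\Lambda(s)\subset\cl(s)$, and likewise $\Lambda(t)\subset\cl(t)$. Now use Lemma \ref{lists}(2).
\end{proof}

The next lemma extends this from differences to certain bilinear expressions.

\begin{lem}\label{bilinear}
Let $j\in\{1,2\}$. Let $\alpha_1,\dots,\alpha_r\in A$, $\beta\in B$ and $t_1,\dots,t_r\in B^\times$, and assume that $|t_i/t_l|_j\notin K$ for $i\neq l$. Put $\rho=\beta+\sum_i\alpha_it_i$.
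\begin{enumerate}
\item If $\rho=0$, then every $\alpha_i$ lies in $K$.
\item If $\rho\neq0$, then $|\rho|_j\in\Pi$.
\end{enumerate}
The same holds with $A$ and $B$ interchanged.
\end{lem}

\begin{proof}
The terms with $\alpha_i\in K$ can be absorbed into $\beta$, and the lemma is clear if no term is left. So assume that $r\geq1$ and that no $\alpha_i$ lies in $K$. We show that $\rho\neq0$ and $|\rho|_j\in\Pi$.

Let $\vec a=(a,\alpha_1,\dots,\alpha_r)$ and $\vec b=(b,\beta,t_1,\dots,t_r)$. By Fact \ref{delta}(4), choose $\vec a'=(a',\alpha'_1,\dots,\alpha_r')$ with the same type as $\vec a$ over $\vec b$ and with $\delta(\vec a'/\vec a\vec b)=\delta(\vec a'/\vec b)$. Put $A'=\cl(a')$ and $\rho'=\beta+\sum_i\alpha_i't_i$. By saturation and Fact \ref{delta}(1), $A'\cap B=K$. Moreover
\begin{equation}\label{cap}
\cl(ab)\cap\cl(a'b)=B .
\end{equation}
Indeed, for $e$ in the intersection,
\[
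\delta(e/\vec b)=\delta(\vec a'/\vec b)-\delta(\vec a'/e\vec b)\leq\delta(\vec a'/\vec b)-\delta(\vec a'/\vec a\vec b)=0 .
\]
Since $\alpha_i\notin B$, it follows that $\alpha_i\neq\alpha_i'$. Put $d_i=|\alpha_i-\alpha_i'|_j>0$. By Lemma \ref{oneside}, $d_i\in A\cup A'$.

\textbf{Claim} The numbers $d_i|t_i|_j$ are pairwise distinct.

Suppose that $d_l/d_i=|t_i/t_l|_j$ with $i\neq l$. This ratio lies in $B\setminus K$, so $d_i,d_l$ are not both in $A$ and not both in $A'$. Say $d_i\in A$ and $d_l\in A'$. Then both lie in $\cl(ab)\cap\cl(a'b)=B$, hence in $K$. This contradiction proves the claim.

It follows that
\[
|\rho-\rho'|_j=d_i|t_i|_j>0\quad\text{for some }i.
\]
As $\rho=0$ would imply $\rho'=0$, both are non-zero. If $|\rho|_j=|\rho'|_j$, then this number lies in $B$ by \eqref{cap}, and we are done.

Suppose that $|\rho|_j>|\rho'|_j$, so that $|\rho|_j=d_i|t_i|_j$. If $d_i\in A$, this lies in $\Pi$. If $d_i\in A'$, it lies in $B$ by \eqref{cap}.

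Finally, if $|\rho'|_j>|\rho|_j$, the same argument shows that $|\rho'|_j$ is a product of positive elements of $A'$ and $B$. The tuples $\vec a'\vec b$ and $\vec a\vec b$ have the same type, so $|\rho|_j\in\Pi$ by saturation and Fact \ref{delta}(1).
\end{proof}

Put $x_i=|a_i-b_i|$ for $i=1,2,3$, and $I=\{i:x_i\neq0\}$. Then $\sum_{i\in I}x_i^p=1$.

\begin{lem}\label{factor}
For every $i\in I$, $x_i\in\Pi$.
\end{lem}

\begin{proof}
For $i\in I$ put $m_i=\pi(x_i)$ and $c_i=\sigma(|x_i|_1)^p$, so that $x_i^p=c_im_i^p$. By Lemma \ref{oneside}, $\sigma(|x_i|_1)$ and $c_i$ lie in $A\cup B$. So it suffices to show that $m_i\in\Pi$. With $c_0=-1$ and $m_0=1$ we have
\[
\sum_{i\in I\cup\{0\}}c_im_i^p=0 .
\]
Only one term is negative, so no proper non-empty subsum vanishes. Partition $I\cup\{0\}$ according to the coset $m_i\Pi$, and suppose that there is more than one class.

\textbf{Claim} Let $J$ be a class and $S_J=\sum_{i\in J}c_im_i^p$. Then $|S_J|_2$ lies in the coset that defines $J$.

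The class $J$ has at most three members. Interchanging $A$ and $B$ if necessary, we can choose $l\in J$ such that $c_i\in A$ for all $i\in J\setminus\{l\}$. For these $i$ write $m_i/m_l=\nu_i\mu_i$ with $\nu_i\in A$ and $\mu_i\in B$ positive. Applying $\pi$, we may assume that $\nu_i,\mu_i\in U$. Then
\[
S_J/m_l^p=c_l+\sum_{i\in J\setminus\{l\}}(c_i\nu_i^p)\,\mu_i^p .
\]
If $c_l\in B$ we take it as the term $\beta$ of Lemma \ref{bilinear}. Otherwise $c_l\in A$, and we treat it as one more summand, with $\mu_l=1$. Whenever $\mu_i/\mu_{i'}\in K$ we merge the two summands, which keeps the coefficient in $A$. For the remaining indices, \eqref{U} gives $|\mu_i^p/\mu_{i'}^p|_2=\mu_i/\mu_{i'}\notin K$. By Lemma \ref{bilinear}(2), $|S_J/m_l^p|_2\in\Pi$. Since $|m_l^p|_2=m_l$, the claim follows.

So the numbers $|S_J|_2$ are non-zero and pairwise distinct, while the $S_J$ add up to zero. This is impossible. Hence there is a single class, and its coset is $m_0\Pi=\Pi$.
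\end{proof}

\begin{lem}\label{split}
For every $i\in I$, $x_i\in A\cup B$.
\end{lem}

\begin{proof}
Let $M=\{i\in I:x_i\notin A\cup B\}$ and suppose that $M\neq\emptyset$. For $i\in M$, use Lemma \ref{factor} to write $x_i=s_it_i$ with $s_i\in A$ and $t_i\in B$ positive. Neither factor lies in $K$.

We have $-b_i+a_i\cdot1\pm s_it_i=0$. If $|t_i|_1\notin K$, then Lemma \ref{bilinear}(1) would give $s_i\in K$. So $|t_i|_1\in K$, and symmetrically $|s_i|_1\in K$. By \eqref{pf},
\begin{equation}\label{cosets}
|s_i^p|_2\in s_iK^\times,\qquad|t_i^p|_2\in t_iK^\times\qquad(i\in M).
\end{equation}

By moving factors in $K$ from $t_i$ to $s_i$, we may assume that any two of the $t_i$ that are congruent modulo $K^\times$ are equal. Let $\tau$ range over their distinct values and put $\alpha_\tau=\sum_{t_i=\tau}s_i^p$. The equation $\sum_{i\in I}x_i^p=1$ takes the form
\[
\beta+\alpha\cdot1+\sum_\tau\alpha_\tau\,\tau^p=0,\qquad\alpha\in A,\ \beta\in B .
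\]
By \eqref{cosets}, the number $1$ and the numbers $|\tau^p|_2$ lie in distinct cosets of $K^\times$. So every $\alpha_\tau$ lies in $K$, by Lemma \ref{bilinear}(1).

Fix $\tau$, and collect the terms of $\alpha_\tau$ for which the $s_i$ are congruent modulo $K^\times$. We get a non-empty sum $\alpha_\tau=\sum_l\lambda_ls_l^p$, where the $\lambda_l\in K$ are positive and the $s_l$ lie in distinct non-trivial cosets of $K^\times$. By \eqref{cosets}, the values $|\lambda_ls_l^p|_2$ are distinct and none lies in $K$. Hence $|\alpha_\tau|_2\notin K$, which contradicts $\alpha_\tau\in K$.
\end{proof}

\begin{thm}\label{space}
Let $p$ be free. For every $\varepsilon>0$ we have $u_{p,3}(n)\leq n^{1+\varepsilon}$ for all large $n$. In particular, $n$ points of $\R^3$ determine at least $n^{1-o(1)}$ distinct $\ell_p$-distances.
\end{thm}

\begin{proof}
If the first statement fails, we are in the situation of this section. By Lemma \ref{split}, two of $x_1,x_2,x_3$ lie in the same one of $A$ and $B$, say in $A$. Then so does the third, because $x_1^p+x_2^p+x_3^p=1$. Thus every $b_i=a_i\pm x_i$ lies in $A$, and $\delta(b/a)=0$. This contradicts \eqref{large}.

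By scaling, each distance occurs at most $u_{p,3}(n)$ times. This gives the second statement.
\end{proof}

\textbf{Question} Let $p$ be free and $d\geq3$. Do $n$ points of $\R^d$ always determine $\Omega(n)$ distinct $\ell_p$-distances?

\section{Lower bounds}\label{sec:lower}

Equally spaced points on a line determine $n-1$ distances, one of which occurs $n-1$ times. So Theorem \ref{plane}(2) is optimal up to the constant, and the exponents in Theorem \ref{space} are optimal.

For $d\geq4$, the construction of Lenz works for every $p$. Place half of the points on each of two $\ell_p$-circles of radius $2^{-1/p}$, centred at the origin and lying in complementary coordinate planes of $\R^4$. This gives $u_{p,d}(n)\geq\lfloor n^2/4\rfloor$.

We end by showing that the bound $O(n\log n)$, valid for typical norms by \cite{ABS}, fails for every free exponent.

\begin{prop}
If $p$ is free, then $u_{p,2}(n)\gg n\log n\,\log\log n/\log\log\log n$.
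\end{prop}

\begin{proof}
Let $k>3p$ be an integer and put $M=k^3$ and $\tau=M^{-p}$. For $S\subset\{1,\dots,k\}$ put
\[
e_S=\sum_{i\in S}\bigl(\tau-(M+i)^{-p}\bigr).
\]
By the mean value theorem, $0\leq e_S\leq pk^2\tau/M<\tau/3$. For positive integers $m$, Proposition \ref{product} gives $|m^{-p}|_2=1/m$. So the numbers $m^{-p}$ are linearly independent over $\Q$, and the $e_S$ are distinct.

For $0<c<\tau/2$ put
\[
\alpha_S=(c+e_S)^{1/p},\qquad\beta_S=(\tau-c-e_S)^{1/p}.
\]
As functions of $c$, the $\alpha_S$ are linearly independent: since $1/p$ is not an integer, their Wronskian is a non-zero multiple of a Vandermonde determinant in the $(c+e_S)^{-1}$. The same holds for the $\beta_S$. A non-zero analytic function has only countably many zeros, so we can fix $c$ for which each of the two families of numbers is linearly independent over $\Q$.

For $i\notin S$ we have $\alpha_S^p+\beta_{S\cup\{i\}}^p=(M+i)^{-p}$. So the vectors
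\[
(M+i)\,(\alpha_S,\beta_{S\cup\{i\}}),\qquad i\notin S,
\]
are $k2^{k-1}$ distinct unit vectors with positive coordinates. Let
\[
P=\Bigl\{\Bigl(\sum_Sl_S\alpha_S,\ \sum_Sl'_S\beta_S\Bigr):l_S,l'_S\in\{0,\dots,4M-1\}\Bigr\}.
\]
This set has $N_k=(4k^3)^{2^{k+1}}$ points. Since $M+i\leq2M$, each of our unit vectors translates at least a quarter of $P$ into $P$. Hence $P$ spans at least $k2^{k-3}N_k$ unit distances.

Given a large $n$, let $k$ be maximal with $N_k\leq n$ and take $\lfloor n/N_k\rfloor$ disjoint translates of $P$. This gives $u_{p,2}(n)\geq k2^{k-4}n$. Finally $\log n$ is of order $2^k\log k$, so $k$ is of order $\log\log n$ and $2^k$ is of order $\log n/\log\log\log n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A+} N. Alon et al., \emph{Remarks on the disproof of the unit distance conjecture}, preprint, 2026.

\bibitem{ABS} N. Alon, M. Buci\'c and L. Sauermann, \emph{Unit and distinct distances in typical norms}, Geom. Funct. Anal. 35 (2025).

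\bibitem{AQ} M. AlQady et al., \emph{Distinct distances with $\ell_p$ metrics}, Comput. Geom. 100 (2022).

\bibitem{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971).

\bibitem{BB} M. Bays and E. Breuillard, \emph{Projective geometries arising from Elekes--Szab\'o problems}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem{BKW} M. Bays, J. Kirby and A. J. Wilkie, \emph{A Schanuel property for exponentially transcendental powers}, Bull. London Math. Soc. 42 (2010).

\bibitem{BCV} A. Berenstein, J. F. Carmona and E. Vassiliev, \emph{Supersimple structures with a dense independent subset}, Math. Log. Q. 63 (2017).

\bibitem{BV} A. Berenstein and E. Vassiliev, \emph{Geometric structures with a dense independent subset}, Selecta Math. 22 (2016).

\bibitem{BMP} P. Brass, W. Moser and J. Pach, \emph{Research Problems in Discrete Geometry}, Springer, 2005.

\bibitem{De} O. Debarre, \emph{Fulton--Hansen and Barth--Lefschetz theorems for subvarieties of abelian varieties}, J. Reine Angew. Math. 467 (1995).

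\bibitem{DMS} A. Dolich, C. Miller and C. Steinhorn, \emph{Expansions of o-minimal structures by dense independent sets}, Ann. Pure Appl. Logic 167 (2016).

\bibitem{Er1} P. Erd\H{o}s, \emph{On sets of distances of $n$ points}, Amer. Math. Monthly 53 (1946).

\bibitem{Er2} P. Erd\H{o}s, \emph{On sets of distances of $n$ points in Euclidean space}, Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl. 5 (1960).

\bibitem{Ga} J. Garibaldi, \emph{Erd\H{o}s distance problem for convex metrics}, Ph.D. thesis, UCLA, 2004.

\bibitem{Hr} E. Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J. Form. Log. 54 (2013).

\bibitem{Ma} J. Matou\v{s}ek, \emph{The number of unit distances is almost linear for most norms}, Adv. Math. 226 (2011).

\bibitem{Mo} P. Monsky, \emph{On dividing a square into triangles}, Amer. Math. Monthly 77 (1970).

\bibitem{ST} D. Sleator and R. Tarjan, \emph{A data structure for dynamic trees}, J. Comput. System Sci. 26 (1983).

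\bibitem{SST} J. Spencer, E. Szemer\'edi and W. Trotter, \emph{Unit distances in the Euclidean plane}, in Graph Theory and Combinatorics, Academic Press, 1984.

\bibitem{Sz} L. Sz\'ekely, \emph{Crossing numbers and hard Erd\H{o}s problems in discrete geometry}, Combin. Probab. Comput. 6 (1997).

\bibitem{Zi} B. Zilber, \emph{Raising to powers in algebraically closed fields}, J. Math. Log. 3 (2003).

\end{thebibliography}

\end{document}
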